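\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mh}{\mathfrak h}
\newcommand{\me}{\mathfrak e}
\newcommand{\K}{\mathcal K}
\newcommand{\nd}{\frac{n-1}{2}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Long-time $L^p$ estimates for waves]{Sharp long-time $L^p$ estimates for the wave equation on asymptotically conic manifolds}
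\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time growth of the wave group on $L^p$ for every long-range asymptotically conic manifold of dimension $n\ge2$. In the non-trapping case we prove the Miyachi--Peral estimate, with the critical number $(n-1)|\frac1p-\frac12|$ of derivatives and a constant independent of time. This is a global-in-time form of the Seeger--Sogge--Stein theorem. It requires no condition on conjugate points, so geometric focusing, which slows down dispersive decay, has no effect on $L^p$ growth. For arbitrary trapping we show that the growth exponent takes only two values. It is $n|\frac1p-\frac12|$ if there are compactly supported quasimodes of infinite order, and $(n-1)|\frac1p-\frac12|$ otherwise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setup}

Two classical estimates govern the size of a wave in $\R^n$. For $0\ne\varphi\in C_c^\infty((0,\infty))$ they read
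\begin{equation}\label{eq:euclid}
\begin{split}
\|e^{-it|D|}\varphi(|D|/\lambda)\|_{L^1\to L^\infty}&\sim\lambda^n\la\lambda t\ra^{-\nd},\\
\|e^{-it|D|}\varphi(|D|/\lambda)\|_{L^1\to L^1}&\sim\la\lambda t\ra^{\nd}.
\end{split}
\end{equation}
The first bounds the height of the wave issued from a point. The second says that this wave occupies a shell of thickness $\lambda^{-1}$ and does not fill the ball of radius $|t|$. Its sharp form is the $L^p$ estimate of Peral \cite{Pe} and Miyachi \cite{Mi}.

Jia and Zhang \cite{JZ} recently studied the first estimate on non-trapping asymptotically conic manifolds. Their bound loses a factor $\la\lambda t\ra^{1/2}$ for each unit of multiplicity of conjugate points. They also observe that $L^p\to L^p$ bounds respond to the geometry in a different way. In this paper we determine the long-time behaviour of the second estimate, for a larger class of metrics and with no assumption on the geodesic flow.

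\begin{definition}
A connected complete Riemannian manifold $(X,g)$ of dimension $n\ge2$, without boundary, is asymptotically conic if outside a relatively compact set it is $[R_0,\infty)_r\times Y$, with $Y$ closed and
\begin{equation}\label{eq:metric}
g=dr^2+r^2\mh(r),\qquad \|\partial_r^j(\mh(r)-\mh_0)\|_{C^l(Y)}\le C_{jl}\,r^{-\mu-j}\quad(j,l\ge0),
\end{equation}
for a metric $\mh_0$ on $Y$ and some $0<\mu<1$.
\end{definition}

The cross section $Y$ may be disconnected. Every long-range symbolic perturbation of a conic or Euclidean metric can be put in the form \eqref{eq:metric}; see \cite{Bo,BM}. This includes the asymptotically conic metrics of \cite{JZ}. We enlarge $R_0$ when convenient, and extend $r$ to a smooth function on $X$ with $r\ge1$ and $|\nabla r|\le1$. Let $P\ge0$ be the Laplacian and put
\[
U(t)=e^{-it\sqrt P},\qquad \varphi_\lambda=\varphi(\sqrt P/\lambda),\qquad \vartheta_p=\Big|\frac1p-\frac12\Big| .
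\]
Operator norms on $L^p$ are computed on $L^2\cap L^p$.

\begin{definition}\label{def:trap}
$X$ is non-trapping if no complete geodesic ray stays in a compact set. $X$ is strongly trapping if there are $\sigma_j\to\infty$ and smooth functions $v_j$, all supported in one compact set, with
\[
\|v_j\|_{L^2}=1,\qquad \|(P-\sigma_j^2)v_j\|_{L^2}=O(\sigma_j^{-N})\quad\text{for every }N.
\]
\end{definition}

A non-resonant elliptic closed geodesic makes $X$ strongly trapping \cite{Ra}. If the cut-off resolvent grows at most polynomially, then $X$ is not strongly trapping. This is the case for non-trapping metrics and for thin hyperbolic trapped sets \cite{NZ}.

\subsection{Focusing, trapping and main results}

Let $H^1_P$ be the Hardy space associated with $P$, recalled in Section~\ref{subsec:hardy}.

\begin{theorem}[The global Miyachi--Peral estimate]\label{thm:main}
Let $X$ be asymptotically conic and non-trapping, and let $1<p<\infty$. If $m\in C^\infty([0,\infty))$ satisfies $|m^{(j)}(\sigma)|\le C_j\la\sigma\ra^{-(n-1)\vartheta_p-j}$ for all $j$, then
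\begin{equation}\label{eq:main}
\sup_{t\ne0}\big\|m(|t|\sqrt P)\,U(t)\big\|_{L^p\to L^p}<\infty .
\end{equation}
For $p=1$ the same holds with the $H^1_P\to L^1$ norm. For $1<p<\infty$ the order $(n-1)\vartheta_p$ cannot be lowered.
\end{theorem}

In particular, with constants independent of $t$,
\begin{gather*}
\|U(t)f\|_{L^p}\le C\big\|(1+t^2P)^{(n-1)\vartheta_p/2}f\big\|_{L^p},\\
\Big\|\frac{\sin t\sqrt P}{\sqrt P}\Big\|_{L^p\to L^p}\le C|t|\quad\text{if }\vartheta_p\le\frac1{n-1}.
\end{gather*}
At a single dyadic frequency we can include $p=1$, and the bounds are two-sided.

\begin{theorem}\label{thm:dyadic}
Let $X$ be asymptotically conic and non-trapping. For $0\ne\varphi\in C_c^\infty((0,\infty))$ and $1\le p\le q\le2$,
\begin{equation}\label{eq:dyadic}
\|U(t)\varphi_\lambda\|_{L^p\to L^q}\sim\lambda^{\frac np-\frac nq}\la\lambda t\ra^{(n-1)\vartheta_q},\qquad \lambda>0,\ t\in\R .
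\end{equation}
Moreover, uniformly in $\lambda>0$ and in continuous $m$ supported in $[\frac12,2]$,
\begin{equation}\label{eq:mult}
\|m(\sqrt P/\lambda)\|_{L^1(X)\to L^1(X)}\sim\|m(|D|)\|_{L^1(\R^n)\to L^1(\R^n)} .
\end{equation}
\end{theorem}

By \eqref{eq:dyadic} and duality, conjugate points can change the size of the $L^p\to L^q$ norm, $p\le q$, only when $p<2<q$. By \eqref{eq:mult}, the continuous $L^1$ spectral multipliers with compact support in $(0,\infty)$ are exactly the Euclidean ones.

We next allow arbitrary trapping. Define the \emph{growth exponent} $\gamma_p(X)$ as the infimum of all $\gamma\ge0$ for which there are $s$ and $C$ with
\begin{equation}\label{eq:growth}
\|U(t)(1+P)^{-s/2}\|_{L^p\to L^p}\le C\la t\ra^{\gamma},\qquad t\in\R .
\end{equation}

\begin{theorem}[Classification of the growth exponent]\label{thm:dichotomy}
Let $X$ be any asymptotically conic manifold, and let $1\le p\le\infty$, $p\neq2$. Then
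\[
\gamma_p(X)=\begin{cases}(n-1)\vartheta_p&\text{if $X$ is not strongly trapping},\\ n\vartheta_p&\text{if $X$ is strongly trapping},\end{cases}
\]
and the infimum is attained.
\end{theorem}

\begin{remark}
The exponent $n\vartheta_p$ is the one given by finite propagation speed alone. So one stable geodesic, in a compactly supported perturbation of $\R^n$, can rule out every power improvement of the trivial bound, however many derivatives are spent.

We do not determine the least $s$ in \eqref{eq:growth} for trapping metrics. We also do not treat potentials or conic singularities.
\end{remark}

\subsection{Strategy of the proof}

For bounded times, Theorem~\ref{thm:main} is essentially the theorem of Seeger, Sogge and Stein \cite{SSS}. That theorem cannot be iterated, since each step loses derivatives. It cannot be rescaled either, since $t^{-2}g$ degenerates to a singular cone.

Consider a source at radius $\rho$. We stop the wave at time $\rho$ and cut it into dyadic annuli $r\sim b$. At this particular time, the annulus $r\sim b$ contains exactly the rays whose impact parameter is comparable to $b$. We follow each piece forwards and backwards in the co-moving coordinates $((r-|\tau|)/b,y)$, where $\tau$ is the time from the cut. In these coordinates the Hamiltonian is integrable in time. Hence the whole passage from the source to the observer is a Fourier integral operator with parameter $h=(\lambda b)^{-1}$, and its bounds do not depend on $t$, $\rho$ or $b$. The local theory applies to it whatever its caustics are. The volumes of the two charts give a factor $(b/\rho)^{(n-1)/2}$, which lets us sum over $b$.

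The remainders are only $O(h^\infty)$ in $L^2$. This is not enough on a ball of radius $t$, because $h$ need not be small in terms of $t$. We therefore prove that the conformal energy stays bounded. It confines the exact solution to a shell whose thickness is independent of time, and so turns small $L^2$ errors into acceptable $L^1$ errors.

Under strong trapping, we select a state with a very long lifetime $T$ and spectral width $1/T$. Once it has leaked out, it equals $e^{i\sigma r}$ times a function that varies on scale nearly $T$ in every direction. Nash's inequality then shows that it fills a volume nearly $T^n$.

\subsection{Literature review and related problems}

Local $L^p$ estimates for variable coefficients are due to Beals \cite{Be} and Seeger--Sogge--Stein \cite{SSS}. Coriasco--Ruzhansky \cite{CR} obtained versions that are global in space. For short-range potentials on $\R^n$, global-in-time bounds follow from the $L^p$ boundedness of wave operators \cite{Ya}.

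On exact cones, scaling reduces the problem to $t=1$. There, M\"uller--Seeger \cite{MS} proved estimates in mixed norms with $L^2$ on the cross section, and Li--Lohou\'e \cite{LL} proved $L^p$ estimates for certain cross sections. See \cite{WXZZ} for recent work on scale-invariant potentials. We are not aware of an earlier proof of \eqref{eq:main}, or of the sharp growth rate, for general non-trapping compactly supported perturbations of the Euclidean metric.

On asymptotically conic manifolds, Guillarmou--Hassell--Sikora \cite{GHS} proved restriction and spectral multiplier theorems. Their Sobolev conditions on the multiplier are sufficient ones, while \eqref{eq:mult} is a characterization at $p=1$. Its deduction from \eqref{eq:dyadic} is in the spirit of Garrig\'os--Seeger \cite{GS}. Global parametrices were used for Strichartz estimates by Metcalfe--Tataru \cite{MT}, Hassell--Zhang \cite{HZ} and Bouclet--Mizutani \cite{BM}.

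Several of our tools come from elsewhere. Lemma~\ref{lem:SSS} is the argument of \cite{SSS}. The co-moving coordinates are those of Friedlander's radiation field \cite{Fr}, and our parametrix in them is a variant of the Isozaki--Kitada construction used in \cite{BM}. The conformal energy is due to Morawetz \cite{Mo}; for its control by local energy decay, compare \cite{OS}. Section~\ref{sec:trap} uses the $r$-weighted multiplier of Dafermos--Rodnianski \cite{DR} and a black box argument in the style of Burq--Zworski \cite{BZ}.

\subsection{Organization of the paper}

Section~\ref{sec:tools} collects analytic tools, and Section~\ref{sec:cone} proves concentration near the light cone. Section~\ref{sec:param} constructs the microlocalized propagator. The upper bounds and Theorems~\ref{thm:main} and \ref{thm:dyadic} are proved in Section~\ref{sec:Lp}. Section~\ref{sec:trap} treats strong trapping. A low frequency estimate is proved in Appendix~\ref{app:low}.

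\section{Analytic tools}\label{sec:tools}

In this section we record the facts about $P$ that we need. An unlabelled norm is the $L^2$ norm or the $L^2$ operator norm. We always take $\varphi,\tilde\varphi\in C_c^\infty((0,\infty))$, with $\tilde\varphi=1$ near $\supp\varphi$. Complex conjugation exchanges $U(t)$ and $U(-t)$, so results for $t\ge0$ extend to $t\le0$.

\subsection{Frequency localization}

Balls in $X$ satisfy $|B(z,a)|\sim a^n$, and the heat kernel is bounded by $Ct^{-n/2}e^{-d(z,z')^2/Ct}$; see for instance \cite{GSC}.

\begin{lemma}\label{lem:basic}
The following hold uniformly in $\lambda>0$ and $t\in\R$.
\begin{enumerate}
\item[(i)] For $\Omega,\Omega'\subset X$ and every $N$,
\[
\|\one_\Omega U(t)\varphi_\lambda\one_{\Omega'}\|+\lambda^{-1}\|\one_\Omega\nabla U(t)\varphi_\lambda\one_{\Omega'}\|\lesssim\la\lambda(d(\Omega,\Omega')-|t|)_+\ra^{-N}.
\]
\item[(ii)] The kernel of $\varphi_\lambda$ is $O(\lambda^n\la\lambda d(z,z')\ra^{-N})$. For $m\in C_c^\infty([0,\infty))$, the norm of $m(\sqrt P/\lambda)$ on $L^1$ is controlled by the support and finitely many derivatives of $m$.
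\item[(iii)] Suppose $0<w(z)\le C_0w(z')\la\lambda d(z,z')\ra$ for all $z,z'$. Then $\|w\varphi_\lambda F\|\lesssim\|wF\|$, and $u=U(t)\varphi_\lambda F$ satisfies
\[
\|w\partial_tu\|\sim\|w\nabla u\|\sim\lambda^{-1}\|wPu\|\sim\lambda\|wu\|,\qquad \|wu\|_{L^\infty}\lesssim\lambda^{n/2}\|wu\| .
\]
The constants depend on $w$ only through $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:cos}
U(t)\varphi_\lambda=\frac\lambda\pi\int\hat\varphi(\lambda(t+t'))\cos(t'\sqrt P)\,dt'.
\end{equation}
Finite propagation speed gives the first bound in (i). The second follows from
\begin{equation}\label{eq:cacc}
\int\zeta^2|\nabla u|^2\lesssim\int(\lambda^2\zeta^2+|\nabla\zeta|^2)|u|^2+\lambda^{-2}\zeta^2|Pu|^2 .
\end{equation}

For the kernel bound, factor $e^{-P/\lambda^2}$ out of $\varphi_\lambda$ on both sides and use (i) with $t=0$. For $m$, subtract $m(0)e^{-\sigma^2}$ and decompose dyadically.

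Finally, cover $X$ by balls of radius $\lambda^{-1}$. Schur's test shows that operators of the form $\varphi_\lambda$ and $\lambda^{-1}\nabla\varphi_\lambda$, and their adjoints, are bounded on $L^2(w^2)$. Each of $u$, $\lambda^{-1}\partial_tu$, $\lambda^{-1}\nabla u$, $\lambda^{-2}Pu$ is obtained from any other by such operators. The $L^\infty$ bound follows from (ii).
\end{proof}

By (i) and Cauchy--Schwarz, if $f$ is supported in a ball of radius $a\ge\lambda^{-1}$, then
\begin{equation}\label{eq:trivial}
\|U(t)\varphi_\lambda f\|_{L^1}\lesssim(a+|t|)^{n/2}\|f\| .
\end{equation}

\subsection{Local energy decay}

We use two known resolvent estimates. They hold for every $\nu>\frac12$, uniformly in $0<\eps<1$, under any trapping.
\begin{itemize}
\item The limiting absorption principle \cite{IS}: $\|r^{-\nu}(P-\sigma^2\pm i\eps)^{-1}r^{-\nu}\|$ is bounded for $\sigma$ in compact subsets of $(0,\infty)$.
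\item The exterior estimate of Cardoso--Vodev \cite{CV}: there are $R_\nu$ and $\sigma_\nu$ such that, with $W_\nu=r^{-\nu}\one_{r\ge R_\nu}$, we have $\|W_\nu(P-\sigma^2\pm i\eps)^{-1}W_\nu\|\lesssim\sigma^{-1}$ for $\sigma\ge\sigma_\nu$.
\end{itemize}
By Stone's formula and Kato's theorem \cite{Ka}, the second estimate gives
\begin{equation}\label{eq:ext}
\|W_\nu\one_I(\sqrt P)\|^2\lesssim|I|,\qquad\int_\R\|W_\nu U(t)\one_I(\sqrt P)f\|^2dt\lesssim\|f\|^2
\end{equation}
for all intervals $I\subset[\sigma_\nu,\infty)$. The first gives \eqref{eq:ext} with $r^{-\nu}$ in place of $W_\nu$, for $I$ in a fixed compact subset of $(0,\infty)$.

Until the end of Section~\ref{subsec:key} we assume that $X$ is not strongly trapping. We take $\nu=\frac12+\frac\mu4$ and $R_0\ge R_\nu$. By Definition~\ref{def:trap} there is $N_0\ge0$ such that, for large $\sigma$,
\begin{equation}\label{eq:noquasi}
\|v\|\lesssim\sigma^{N_0-1}\|(P-\sigma^2)v\|\qquad\text{if $v$ is smooth and supported in }\{r\le5R_0\}.
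\end{equation}
If $X$ is non-trapping we take $N_0=0$. Then \eqref{eq:noquasi} is the usual non-trapping estimate, a consequence of semiclassical propagation of singularities \cite{Zw}. Put
\[
D_\lambda=\lambda^{-1}+\la\lambda\ra^{2N_0},\qquad \ell=\max(R_0,M/\lambda),\qquad \me=|\partial_tu|^2+|\nabla u|^2+\lambda^2|u|^2 ,
\]
where $M\ge1$ is a constant to be fixed in Section~\ref{sec:cone}. Note that $\ell\lesssim D_\lambda$.

\begin{lemma}\label{lem:LED}
For all $\lambda>0$, the function $u=U(t)\varphi_\lambda F$ satisfies
\[
\int_\R\int_{r\ge2\ell}(r/\ell)^{-2\nu}\me\,dg\,dt\lesssim\ell\lambda^2\|F\|^2,\qquad
\int_\R\int_{r\le2\ell}\me\,dg\,dt\lesssim D_\lambda\lambda^2\|F\|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:cacc} it suffices to prove this with $\lambda^2|u|^2$ in place of $\me$, on the larger regions $r\ge\ell$ and $r\le4\ell$. Small $\lambda$ are treated in Proposition~\ref{prop:low}. For $\lambda$ in a compact subset of $(0,\infty)$ we use the limiting absorption principle.

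For large $\lambda$ we have $\ell=R_0$, and the first bound is \eqref{eq:ext}. The time Fourier transform of $u$ solves $(P-\sigma^2)\hat u(\sigma)=0$. Let $\chi=1$ on $\{r\le4R_0\}$, with support in $\{r\le5R_0\}$. By \eqref{eq:noquasi} and \eqref{eq:cacc},
\[
\|\chi\hat u(\sigma)\|\lesssim\lambda^{N_0-1}\|[P,\chi]\hat u(\sigma)\|\lesssim\lambda^{N_0}\|\hat u(\sigma)\|_{L^2(3R_0\le r\le6R_0)}.
\]
Plancherel's theorem and \eqref{eq:ext} give the second bound.
\end{proof}

\section{Concentration near the light cone}\label{sec:cone}

In this section we show that a wave starting in $\{r\le b\}$ stays in a shell whose thickness does not grow with time.

\subsection{Energy identities on the end}

On the end write $dg=k^2\,dr\,dy$, where $dy$ is the volume of $\mh_0$, and put $\psi=ku$. The wave equation becomes
\begin{equation}\label{eq:psi}
\partial_+\partial_-\psi+r^{-2}L(r)\psi=0,\qquad\partial_\pm=\partial_t\pm\partial_r .
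\end{equation}
Here $L(r)$ is a second order operator on $Y$, symmetric with respect to $dy$. It differs from $\Delta_{\mh_0}+\frac{(n-1)(n-3)}4$ by an operator whose coefficients are symbols of order $-\mu$ in $r$. With the norm and inner product of $L^2(Y)$, define the following functions of $(t,r)$:
\[
q=\la r^{-2}L\psi,\psi\ra_Y,\qquad q_1=\la\partial_r(r^{-2}L)\psi,\psi\ra_Y,\qquad\alpha=r^{-2}\|\psi\|_{H^1(Y)}^2 .
\]
In $q_1$ the derivative acts only on the coefficients. Then
\begin{equation}\label{eq:q}
c\alpha-Cr^{-2}\|\psi\|_Y^2\le q\le C\alpha,\qquad|rq_1+2q|\lesssim r^{-\mu}\alpha .
\end{equation}
Pairing \eqref{eq:psi} with $\partial_\pm\psi$ gives
\begin{equation}\label{eq:null}
\partial_\mp\|\partial_\pm\psi\|_Y^2+\partial_\pm q=\pm q_1 .
\end{equation}
For $j=0,2$ put
\[
e_j=\sum_\pm(t\pm r)^j\big(\|\partial_\pm\psi\|_Y^2+q\big),\qquad
\mathcal F_j=\sum_\pm\pm(t\pm r)^j\big(q-\|\partial_\pm\psi\|_Y^2\big).
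\]
Multiplying \eqref{eq:null} by $(t\pm r)^j$ and adding, we obtain
\begin{equation}\label{eq:cons}
\partial_te_0+\partial_r\mathcal F_0=0,\qquad\partial_te_2+\partial_r\mathcal F_2=4t(rq_1+2q).
\end{equation}

\subsection{The conformal energy}

\begin{proposition}\label{prop:conf}
If $F$ is supported in $\{r\le b\}$, then for all $t\in\R$ and $\lambda>0$,
\[
\big\|(|t|-r)\,U(t)\varphi_\lambda F\big\|\lesssim(b+D_\lambda)\|F\| .
\]
\end{proposition}

\begin{proof}
Let $t\ge0$ and $u=U(t)\varphi_\lambda F$. Let $E=\|\partial_tu\|^2+\|\nabla u\|^2\sim\int\me$ be the conserved energy. Choose $0\le\chi(r)\le1$ vanishing for $r\le\ell$, equal to $1$ for $r\ge2\ell$, with $|\chi'|\lesssim\ell^{-1}$. Define
\[
E_{\rm in}=2E-\int\chi e_0\,dr,\qquad \K(t)=\int\chi e_2\,dr+t^2E_{\rm in}+\ell^2E .
\]
All integrals converge by Lemma~\ref{lem:basic}(i). The identity $|\psi_r|^2+k^{-1}k_{rr}|\psi|^2=k^2|u_r|^2+(kk_r|u|^2)_r$ gives
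\begin{equation}\label{eq:Ein}
E_{\rm in}=2\int(1-\chi)(|\partial_tu|^2+|\nabla u|^2)\,dg+O\big(\ell^{-2}\|u\|^2_{L^2(\ell\le r\le2\ell)}\big).
\end{equation}

\emph{Coercivity.} Put $w=\ell+|t-r|$. We have $\sum_\pm(t\pm r)^2\|\partial_\pm\psi\|_Y^2\ge2(t-r)^2\|\psi_t\|_Y^2$. Also $t/r\le w/\ell$ for $r\ge\ell$, and $w\le t+3\ell$ for $r\le2\ell$. So \eqref{eq:q} and \eqref{eq:Ein} yield
\[
\K\ge c\|w\partial_tu\|^2+c\,t^2\!\int\chi\alpha\,dr-C\ell^{-2}\|wu\|^2 ,
\]
with $c$ and $C$ independent of $M$. Since $\lambda\ell\ge M\ge 1$, Lemma~\ref{lem:basic}(iii) bounds the last term by $CM^{-2}\|w\partial_tu\|^2$. We fix $M$ so large that
\begin{equation}\label{eq:coercive}
\K(t)\gtrsim\lambda^2\|wu\|^2+t^2\!\int\chi\alpha\,dr+\ell^2E .
\end{equation}
The same lemma gives $\K(0)\lesssim\lambda^2(b+\ell)^2\|F\|^2$.

\emph{Evolution.} By \eqref{eq:cons},
\[
\K'=4t\int\chi(rq_1+2q)\,dr+\int\chi'(\mathcal F_2-t^2\mathcal F_0)\,dr+2tE_{\rm in},
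\]
and therefore
\begin{equation}\label{eq:Kprime}
|\K'|\lesssim t\int_{2\ell}^\infty r^{-\mu}\alpha\,dr+(t+\ell)\int_{r\le2\ell}\me\,dg .
\end{equation}
For $r\ge\ell$ we have $\alpha\lesssim\int_Y\me\,k^2dy$. In particular $|\K'|\lesssim(t+\ell)E$. Thus, for any fixed $C_*$,
\begin{equation}\label{eq:Kbound}
\K(t)\lesssim\lambda^2(b+D_\lambda)^2\|F\|^2\qquad\text{for }t\le C_*D_\lambda .
\end{equation}

Now let $T\ge C_*D_\lambda\ge16\ell$. Put $I=[T,9T/8]$ and $\K_I=\sup_I\K$, and integrate \eqref{eq:Kprime} over $I$. By \eqref{eq:coercive}, the region $r\ge T/4$ contributes $O(T^{-\mu}\K_I)$. In the region $r\le T/4$ write
\[
u(t)=U(t-T)\tilde\varphi_\lambda(G_1+G_2),\qquad G_1=\one_{r\le T/2}\,u(T),\quad G_2=\one_{r>T/2}\,u(T).
\]
By Lemma~\ref{lem:basic}(i), $G_2$ contributes $O(T^2(\lambda T)^{-3}E)=O(\ell T^{-1}\K_I)$. By \eqref{eq:coercive}, $\lambda^2\|G_1\|^2\lesssim T^{-2}\K_I$. We also have $r^{-\mu}\le(T/\ell)^{1-\mu/2}(r/\ell)^{-2\nu}$ for $r\le T$. So Lemma~\ref{lem:LED} bounds the contribution of $G_1$ by a multiple of
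\[
T\big((T/\ell)^{1-\mu/2}\ell+D_\lambda\big)T^{-2}\K_I .
\]
Altogether,
\[
\K_I\le\K(T)+C(D_\lambda/T)^{\mu/2}\K_I .
\]
Take $C_*$ large and iterate over $T=(9/8)^jC_*D_\lambda$. The resulting product converges, so \eqref{eq:Kbound} holds for all $t\ge0$. The proposition now follows from \eqref{eq:coercive}.
\end{proof}

\begin{corollary}\label{cor:shell}
Let $F$ be supported in $\{r\le b\}$, and put $B=b+D_\lambda$ and $u=U(t)\varphi_\lambda F$. For $W\ge B$,
\begin{align}
\|u\|_{L^1(|r-|t||\ge W)}&\lesssim BW^{-1/2}(|t|+B)^{\nd}\|F\|,\label{eq:tail}\\
\|u\|_{L^1}&\lesssim B^{1/2}(|t|+B)^{\nd}\|F\|.\label{eq:rough}
\end{align}
\end{corollary}

\begin{proof}
On $\{r\le4(|t|+B)\}$, \eqref{eq:tail} follows from Proposition~\ref{prop:conf} and Cauchy--Schwarz. The rest of the region is covered by dyadic annuli $r\sim R\gtrsim W$. By Lemma~\ref{lem:basic}(i), each contributes at most $R^{n/2}(\lambda R)^{-(n+1)/2}\|F\|\le B^{(n+1)/2}R^{-1/2}\|F\|$. This proves \eqref{eq:tail}.

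For \eqref{eq:rough}, take $W=B$ and use Cauchy--Schwarz on the remaining shell, which has volume $O(B(|t|+B)^{n-1})$.
\end{proof}

\section{The microlocalized propagator}\label{sec:param}

In this section we work at a length scale $b$, with semiclassical parameter $h=(\lambda b)^{-1}\lesssim1$. We write $O(h^\infty)$ for a function or operator whose $L^2$ norm is at most $C_Nh^N$ for every $N$. All constants are independent of $b$, $\lambda$ and time.

\subsection{Uniform Fourier integral operators}

We call $S$ a \emph{uniform Fourier integral operator} if it is a sum of $O(1)$ operators on $\R^n$ of the form
\begin{equation}\label{eq:FIO}
f\mapsto(2\pi h)^{-n}\iint e^{i(\phi(x,\xi)-\Psi(x')\cdot\xi)/h}\,\mathsf a(x,x',\xi)f(x')\,dx'd\xi .
\end{equation}
Here $\mathsf a$ is supported in a fixed compact subset of $\R^{2n}\times(\R^n\setminus0)$. The phase $\phi$ is real and homogeneous of degree one in $\xi$, and $\Psi$ is a change of coordinates. On a neighbourhood of fixed size of the support, $\mathsf a$, $\phi$ and $\Psi$ are bounded in $C^\infty$, and $|\det\phi''_{x\xi}|$ and $|\det\Psi'|$ are bounded below.

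Such operators are uniformly bounded on $L^2$. Modulo $O(h^\infty)$, they are stable under adjoints, products and $C^\infty$-bounded changes of coordinates, and they obey Egorov's theorem. This is the standard calculus of canonical graphs; see \cite[\S\S25.2--25.3]{Ho} and \cite[Chapters 10--11]{Zw}. The number of terms stays bounded because bounded subsets of $C^\infty$ are precompact.

\begin{lemma}\label{lem:SSS}
A uniform Fourier integral operator satisfies
\begin{equation}\label{eq:SSS1}
\|Sf\|_{L^1}\lesssim h^{-\nd}\|f\|_{L^1}.
\end{equation}
If $f$ is supported in a ball of radius $\delta$, with $h\lesssim\delta\lesssim1$, then also
\begin{equation}\label{eq:SSS2}
\|Sf\|_{L^1}\lesssim h^{-\nd}\delta^{n/2}(h/\delta)^{1/2}\|f\| .
\end{equation}
\end{lemma}

\begin{proof}
We follow \cite{SSS}. After a partition of unity and a change of variables, $\Psi$ is the identity and $x\mapsto\phi'_\xi(x,\xi)$ is injective. Cut the $\xi$ integral into $O(h^{-(n-1)/2})$ sectors of aperture $h^{1/2}$, centred at unit vectors $\omega$. On each sector, $h^{-1}(\phi(x,\xi)-\phi'_\xi(x,\omega)\cdot\xi)$ is bounded together with its derivatives at the scale of the sector. Integration by parts bounds the corresponding kernel by
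\begin{gather*}
|S_\omega(x,x')|\lesssim h^{-\frac{n+1}2}\big(1+d_\omega(x,x')/h\big)^{-N},\\
d_\omega(x,x')=|\omega\cdot(\phi'_\xi(x,\omega)-x')|+|\phi'_\xi(x,\omega)-x'|^2 .
\end{gather*}
Thus $\int|S_\omega|\,dx\lesssim1$, which gives \eqref{eq:SSS1}.

Let $x_0$ be the centre of the ball. Let $\mathcal E$ be the set of $x$ in the support with $d_\omega(x,x_0)\le C\delta$ for some $\omega$. By Taylor's formula, $d_{\omega'}\lesssim d_\omega+\delta$ when $|\omega-\omega'|\le\delta^{1/2}$. So $\mathcal E$ is covered by $O(\delta^{-(n-1)/2})$ sets of measure $O(\delta^{(n+1)/2})$, and $|\mathcal E|\lesssim\delta$. For $C$ large, $d_\omega(x,x')\ge\delta$ whenever $x\notin\mathcal E$ and $x'\in\supp f$. Hence
\[
\|Sf\|_{L^1}\lesssim\delta^{1/2}\|f\|+h^{-\nd}(h/\delta)\|f\|_{L^1},
\]
which implies \eqref{eq:SSS2} because $n\ge2$.
\end{proof}

\subsection{Geodesics on the end}

Along a unit speed geodesic in $\{r\ge R_0\}$, let $\eta\in T^*Y$ be the angular momentum and put $J=|\eta|_{\mh(r)}$. Then $\dot r^2+J^2/r^2=1$.

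\begin{lemma}\label{lem:geo}
If $R_0$ is large, then along any geodesic segment in $\{r\ge R_0\}$ the function $r$ is convex and $J$ varies by at most a factor $2$. For such a segment starting at $t=0$, the following also hold.
\begin{enumerate}
\item[(a)] If $r(0)\lesssim b$, there is $C_1$ such that $|r(t)-t|\le C_1b$ and $J\le C_1b$ for $t\ge0$, and $\dot r\ge\frac12$ for $t\ge C_1b$.
\item[(b)] If $r(0)\ge b/2$, $\dot r(0)>0$ and $J(0)\le b/16$, then $r(t)\ge t+7b/16$ for $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Hamilton's equations give $\ddot r=J^2r^{-3}(1+O(r^{-\mu}))$ and $|\dot J|\lesssim r^{-1-\mu}|\dot r|J$. So $r$ is convex, $\dot r$ changes sign at most once, and $\log J$ varies by $O(R_0^{-\mu})$.

We also have $(r^2)''\ge1$. In (a) this gives $r\ge t/2$ and $\dot r>0$ for $t\ge8r(0)$. Then $0\le1-\dot r\le J^2/r^2\lesssim b^2/t^2$, and (a) follows by integration.

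In (b), $r$ increases and $J\le b/8$, so $r\ge(b+t)/2$. Hence $\int_0^\infty(1-\dot r)\,dt\le\int_0^\infty J^2r^{-2}dt\le b/16$.
\end{proof}

\subsection{The propagator in co-moving coordinates}

For a chart $\kappa$, let $\kappa_*$ be restriction to its domain followed by the unitary push-forward to $L^2(\R^n)$. Let $\kappa^*$ be the adjoint.

We first recall the short time theory. There is $c_0>0$ such that, for $0<b\le r(z_0)$, the metric $b^{-2}g$ is bounded in $C^\infty$ in its normal coordinates $\kappa_0$ on $B(z_0,10c_0b)$. Let $\chi$ be a cutoff at scale $b$ supported in $B(z_0,2c_0b)$. Then \eqref{eq:cos}, finite propagation speed and the Lax--H\"ormander parametrix give
\begin{equation}\label{eq:short}
U(t)\varphi_\lambda\chi=\kappa_0^*S\kappa_{0*}+O(h^\infty),\qquad|t|\le c_0b .
\end{equation}
Here $S$ is a uniform Fourier integral operator associated with the geodesic flow. For $t=0$ it is pseudodifferential.

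A \emph{microlocal cutoff at scale $b$} is an operator $A=\kappa_0^*S\kappa_{0*}$, where $\kappa_0$ is a normal chart for $b^{-2}g$ at a point with $r\sim b$, and $S$ is of the form \eqref{eq:FIO} with phase $(x-x')\cdot\xi$. The \emph{rays} of $A$ are the unit speed geodesics whose initial directions come from its microsupport.

A chart $\kappa$ with bounded image has \emph{type $(b,\tau)$} if its domain lies in $\{|r-|\tau||\lesssim b\}$ and
\begin{equation}\label{eq:chart}
dg\sim b(b+|\tau|)^{n-1}dx,\qquad|\kappa(z)-\kappa(z')|\lesssim d(z,z')/b .
\end{equation}

\begin{proposition}\label{prop:param}
Let $b\ge\max(1,\lambda^{-1})$ and $\tau\in\R$, and let $A$ be a microlocal cutoff at scale $b$ in the chart $\kappa_0$. Assume one of the following:
\begin{enumerate}
\item[(a)] between times $0$ and $\tau$ the rays of $A$ stay in $\{r\ge\max(cb,R_0)\}$, for a fixed $c>0$;
\item[(b)] $b=1$ and $X$ is non-trapping.
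\end{enumerate}
Then, uniformly in $\tau$,
\[
U(\tau)A=\sum_i\kappa_i^*S_i\kappa_{0*}+O(h^\infty).
\]
The sum has $O(1)$ terms, the $\kappa_i$ have type $(b,\tau)$, and the $S_i$ are uniform Fourier integral operators. We can arrange that the range of the sum is supported where $|r-r(\gamma(\tau))|\le b/100$ for some ray $\gamma$ of $A$.
\end{proposition}

\begin{proof}
Let $\tau\ge0$. For any fixed $s_0$ and $\tau\le s_0b$, compose $O(1)$ steps of the form \eqref{eq:short}, at a scale comparable to $b$. Inserting microlocal cutoffs along the rays by Egorov's theorem gives the claim in this case.

Now let $\tau>s_0b$. The conclusions of Lemma~\ref{lem:geo}(a) hold for the rays of $A$ at times $t\ge C_1b$. In case (b) this is because, by compactness, all rays enter the end with $\dot r>0$ within a bounded time. The constant $C_1$ does not depend on $s_0$, which we now take large in terms of $C_1$. With local coordinates $y$ on $Y$, put
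\[
s=t/b,\qquad x=(x_1,y),\qquad x_1=(r-t)/b .
\]
For each $s\ge s_0$, the coordinates $x$ restricted to $|x_1|\le3C_1$ form a chart of type $(b,bs)$.

By the first case, $U(s_0b)A=\sum_iA_iU(s_0b)A+O(h^\infty)$. Here the $A_i$ are $O(1)$ pseudodifferential operators in such charts at $s=s_0$, with small microsupports close to the rays. Writing $\xi=(\xi_1,\eta)$, we have $|x_1|\le2C_1$, $\xi_1\sim1$ and $|\eta|\lesssim C_1$ on these microsupports. It remains to describe $U((s-s_0)b)A_i$.

\emph{The phase.} By \eqref{eq:psi}, the operator $b^2(\partial_t^2+P)$ becomes
\[
\Box=\partial_s^2-2\partial_s\partial_{x_1}+(s+x_1)^{-2}L(b(s+x_1)),
\]
with $L$ conjugated by the coordinate density of $dy$. Its coefficients are bounded with all derivatives, uniformly in $b$. The outgoing eikonal equation is
\[
\partial_s\phi+H(s,x,\phi'_x)=0,\qquad H=\big(\xi_1^2+(s+x_1)^{-2}|\eta|^2_{\mh(b(s+x_1))}\big)^{1/2}-\xi_1 .
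\]
On a fixed neighbourhood of the region above, $H$ and all its derivatives are $O(s^{-2})$. By Gronwall's inequality, its flow from $s_0$ to any $s\ge s_0$ is $O(s_0^{-1})$-close to the identity in each $C^l$. So for $s_0$ large, the solution with $\phi(s_0,x,\xi)=x\cdot\xi$ exists for all $s\ge s_0$. It is homogeneous in $\xi$ and equals $x\cdot\xi+O(s_0^{-1})$ in each $C^l$. Moreover $\partial_s\phi$ and all its derivatives are $O(s^{-2})$.

\emph{The amplitude.} We have
\[
e^{-i\phi/h}\,\Box(e^{i\phi/h}\mathsf a)=\frac{2i}h\big((\partial_s\phi-\partial_{x_1}\phi)\partial_s+V\big)\mathsf a+\Box\mathsf a .
\]
Here $\partial_{x_1}\phi-\partial_s\phi\sim1$, and $V$ is a first order operator in $x$ whose coefficients are $O(s^{-2})$ with all derivatives. We solve the transport equations for $\mathsf a\sim\sum h^j\mathsf a_j$.

By induction, $\mathsf a_j$ is bounded with all derivatives, while $\partial_s\mathsf a_j$ and $\Box\mathsf a_j$ are $O(s^{-2})$ with all derivatives. The supports move with the flow of $H$. Let $v(s)$ be given by \eqref{eq:FIO}, with this phase, $\Psi(x')=x'$, and this amplitude times a cutoff in $x'$. For $\|f\|=1$ we obtain
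\begin{equation}\label{eq:boxv}
\int_{s_0}^\infty\|\Box v(s)\|\,ds=O(h^\infty).
\end{equation}
Put $\mathcal D=i\lambda^{-1}\partial_t=ih(\partial_s-\partial_{x_1})$. To leading order it multiplies the amplitude by $\partial_{x_1}\phi-\partial_s\phi\ge c>0$. We can therefore choose the $\mathsf a_j(s_0)$ recursively so that $\mathcal Dv(s_0)=A_if+O(h^\infty)$.

\emph{Comparison with the half-wave group.} Regard $v$ as a function on $X$, and put $v_\pm=(\mathcal D\pm\lambda^{-1}\sqrt P)v$. By \eqref{eq:boxv} and Duhamel's formula,
\[
v_\pm(s)=U(\pm(s-s_0)b)\,v_\pm(s_0)+O(h^\infty),\qquad s\ge s_0 .
\]
Take $0\ne\theta\in C_c^\infty((s_0,s_0+1))$. Non-stationary phase in time, applied to $\mathcal Dv$ and $\nabla v$, shows that the part of $\theta v_-$ with time frequency $\mathcal D\le c/2$ is $O(h^\infty)$. The part with $\mathcal D>c/2$ is $O(h^\infty)$ by the last formula, because $\sqrt P\ge0$. Hence $v_-(s_0)=O(h^\infty)$. Since $2\mathcal Dv=v_++v_-$, we conclude that
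\[
U((s-s_0)b)A_if=\mathcal Dv(s)+O(h^\infty).
\]
The map $f\mapsto\mathcal Dv(s)$ is a uniform Fourier integral operator. The support statement follows by taking the microsupports of the $A_i$ small enough.
\end{proof}

\section{The $L^p$ estimate for the wave equation}\label{sec:Lp}

In this section we first estimate the wave issued from a ball. We then deduce Theorems~\ref{thm:main} and \ref{thm:dyadic}, and the first case of Theorem~\ref{thm:dichotomy}.

\subsection{The wave issued from a ball}\label{subsec:key}

\begin{proposition}\label{prop:key}
Let $\lambda^{-1}\le a\le t$, and let $f$ be supported in $B(z_0,a)$ with $\|f\|=1$. Then
\begin{equation}\label{eq:key}
\|U(t)\varphi_\lambda f\|_{L^1}\lesssim(\lambda t)^{\nd}a^{n/2}(\lambda a)^{-1/4}+D_\lambda^{1/2}t^{\nd}.
\end{equation}
If $X$ is non-trapping, the last term can be omitted.
\end{proposition}

\begin{proof}
Put $\rho=r(z_0)$ and $Q=(\lambda t)^{\nd}a^{n/2}$. Note that
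\begin{equation}\label{eq:Q}
\lambda^{-n/2}\le\lambda^{-1/2}t^{\nd}\le a^{1/2}t^{\nd}\le Q(\lambda a)^{-1/2}.
\end{equation}

Suppose first that $t\le c_0\rho$, and use \eqref{eq:short} with $b=t/c_0$. By \eqref{eq:SSS2} with $\delta=a/b$, the main term has $L^1$ norm $O(Q(\lambda a)^{-1/2})$. The remainder has $L^1$ norm $O(b^{n/2}h^N)=O(\lambda^{-n/2})$, by Cauchy--Schwarz on $B(z_0,10t)$ and Lemma~\ref{lem:basic}(i) outside it. From now on $t>c_0\rho$, so $\tau=t-\rho$ satisfies $|\tau|\lesssim t$.

\emph{Step 1: cutting at time $\rho$.} Let $b_0=100R_0\max(a,1)$. Take a dyadic partition $1=\chi_0(r)+\sum_b\chi_b(r)$ over $b=2^jb_0$, $j\ge1$, with $\supp\chi_0\subset\{r\le2b_0\}$ and $\supp\chi_b\subset\{b/2\le r\le2b\}$. Put
\[
v=U(\rho)\tilde\varphi_\lambda f,\qquad u_0=U(\tau)\varphi_\lambda\chi_0v,\qquad u_b=U(\tau)\varphi_\lambda\chi_bv .
\]
Then $U(t)\varphi_\lambda f=u_0+\sum_bu_b$. For each $b$ let $h=(\lambda b)^{-1}$ and $B=2b+D_\lambda$. Since $b\ge\max(1,\lambda^{-1})$, we have
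\begin{equation}\label{eq:B}
B\lesssim bh^{-2N_0}.
\end{equation}
If $b>10\rho$, then $\chi_bv=O(h^\infty)$ by Lemma~\ref{lem:basic}(i). As $b\le t/h$, \eqref{eq:rough} and \eqref{eq:B} give $\|u_b\|_{L^1}\lesssim h\lambda^{-1/2}t^{\nd}$. These terms have an acceptable sum by \eqref{eq:Q}.

\emph{Step 2: the structure of $u_b$ for $b\le10\rho$.} Write $\varphi_\lambda\chi_b=\sum A+O(h^\infty)$, with $O(1)$ microlocal cutoffs $A$ at scale $b$. The rays of each $A$ start in $\supp\chi_b$, and their initial data form a set of small fixed diameter for $b^{-2}g$. Choose one ray $\gamma$ of $A$. By continuous dependence, the other rays stay close to $\gamma$ for times $O(b)$, as long as $r(\gamma)\ge b/40$. There are three cases.

(1) \emph{The backward ray reaches $\{r<b/8\}$ within time $\rho$.} Let $t_1\le\rho$ be the first time with $r(\gamma(-t_1))=b/8$. Then $t_1\ge3b/8$, and $t_1\lesssim b$ by Lemma~\ref{lem:geo}(a). Proposition~\ref{prop:param} applied to $U(-t_1)A^*$ gives
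\[
Av=AU(t_1)\,\one_{r\le b/6}\,U(\rho-t_1)\tilde\varphi_\lambda f+O(h^\infty).
\]
The distance from $\supp f$ to $\{r\le b/6\}$ is at least $\rho-a-b/6\ge\rho-t_1+b/10$. So $Av=O(h^\infty)$ by Lemma~\ref{lem:basic}(i).

(2) \emph{The forward ray reaches $\{r<b/40\}$.} By Lemma~\ref{lem:geo}, $\gamma$ has $J(0)\le b/20$ and $\dot r(0)<0$. So all rays of $A$ have $J(0)\le b/16$ and $\dot r(0)<0$. By Lemma~\ref{lem:geo}(b), at time $-\rho$ they lie in $\{r\ge\rho+7b/16\}$. Proposition~\ref{prop:param} applied to $U(-\rho)A^*$ gives
\[
Av=AU(\rho)\,\one_{r\ge\rho+b/4}\,\tilde\varphi_\lambda f+O(h^\infty)=O(h^\infty).
\]

(3) \emph{Neither occurs.} Then all rays of $A$ stay in $\{r\ge b/80\}$ during $[-\rho,\infty)$. For times $O(b)$ this follows from closeness to $\gamma$. Afterwards the rays move outwards, by Lemma~\ref{lem:geo}(a) and convexity. The same is true for a slightly larger cutoff $\tilde A$ in the same chart, chosen so that $A\tilde\varphi_\lambda=A\tilde A^*+O(h^\infty)$. Thus
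\[
U(\tau)Av=\big(U(\tau)A\big)\big(U(-\rho)\tilde A\big)^*f+O(h^\infty),
\]
and Proposition~\ref{prop:param} applies to both factors.

Composing the two factors, we obtain
\begin{equation}\label{eq:structure}
u_b=\tilde u_b+O(h^\infty),\qquad\tilde u_b=\sum\kappa^*S\kappa'_*f .
\end{equation}
The sum has $O(1)$ terms, $S$ is a uniform Fourier integral operator, $\kappa$ has type $(b,\tau)$, and $\kappa'$ has type $(b,\rho)$.

\emph{Step 3: the main terms.} Since $b\lesssim\rho\lesssim t$, \eqref{eq:chart} gives
\[
\|\kappa^*G\|_{L^1}\lesssim(bt^{n-1})^{1/2}\|G\|_{L^1},\qquad\|\kappa'_*f\|_{L^1}\lesssim(b\rho^{n-1})^{-1/2}a^{n/2}.
\]
Also $\kappa'_*f$ has $L^2$ norm at most $1$ and is supported in a ball of radius $O(a/b)$. Hence \eqref{eq:SSS1} and \eqref{eq:SSS2} give, respectively,
\[
\|\tilde u_b\|_{L^1}\lesssim Q\,(b/\rho)^{\nd},\qquad\|\tilde u_b\|_{L^1}\lesssim Q\,(\lambda a)^{-1/2}.
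\]
Their geometric mean sums over $b\le10\rho$ to $O(Q(\lambda a)^{-1/4})$.

\emph{Step 4: the remainders.} Let $W=CBh^{-N}$, with $C$ and $N$ large and fixed. Then $\tilde u_b$ is supported in the shell $|r-|\tau||\le W$. On this shell we use \eqref{eq:structure} and Cauchy--Schwarz. Outside it we apply \eqref{eq:tail} to $u_b$. For every $N'$ this gives
\[
\|u_b-\tilde u_b\|_{L^1}\lesssim h^{N'}W^{1/2}(t+W)^{\nd}+h^{N/2}B^{1/2}(t+B)^{\nd}.
\]
Use \eqref{eq:B} and $b\lesssim t$, and choose first $N$ and then $N'$. The right side is then $O(h^2b^{1/2}t^{\nd})=O(h\lambda^{-1/2}t^{\nd})$, which again has an acceptable sum.

\emph{Step 5: the central piece.} By \eqref{eq:rough},
\begin{equation}\label{eq:central}
\|u_0\|_{L^1}\lesssim(a+D_\lambda)^{1/2}(t+D_\lambda)^{\nd}.
\end{equation}
With \eqref{eq:Q}, this proves \eqref{eq:key} for $t\ge D_\lambda$. For $t\le D_\lambda$, \eqref{eq:key} follows directly from \eqref{eq:trivial}.

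Now let $X$ be non-trapping, so that $D_\lambda=\lambda^{-1}+1$. If $a\ge1$, then $D_\lambda\le2a$, and \eqref{eq:central} is $O(Q(\lambda a)^{-1/2})$. If $a<1$, then $\lambda>1$ and $\chi_0$ is a fixed cutoff. We treat $u_0$ as a piece at scale $b=1$. By Proposition~\ref{prop:param}(b), the argument of case (3) applies to every microlocal cutoff. So \eqref{eq:structure} holds for $u_0$, and Steps 3 and 4 complete the proof.
\end{proof}

\subsection{Frequency localized estimates}

By Lemma~\ref{lem:basic}(ii), we can write $\tilde\varphi_\lambda f=\sum f_j$, where each $f_j$ is supported in a ball of radius $\lambda^{-1}$ and $\sum\lambda^{-n/2}\|f_j\|\lesssim\|f\|_{L^1}$. Apply \eqref{eq:trivial} or Proposition~\ref{prop:key} with $a=\lambda^{-1}$, and then interpolate with $L^2$ and use duality. For $1\le p\le\infty$ we obtain
\begin{equation}\label{eq:three}
\|U(t)\varphi_\lambda\|_{L^p\to L^p}\lesssim
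\begin{cases}
\la\lambda t\ra^{n\vartheta_p}&\text{for every }X,\\
\la\lambda t\ra^{(n-1)\vartheta_p}\la\lambda\ra^{(2N_0+1)\vartheta_p}&\text{if $X$ is not strongly trapping},\\
\la\lambda t\ra^{(n-1)\vartheta_p}&\text{if $X$ is non-trapping}.
\end{cases}
\end{equation}

Lower bounds come from transplantation. In normal coordinates at points $z_j\to\infty$, the metric converges to the Euclidean one in $C^\infty_{\rm loc}(\R^n)$. For test functions $f,f'$ placed in these coordinates, $\la\cos(t\sqrt P)f,f'\ra$ therefore converges to its Euclidean value. So the spectral measures converge weakly. Hence on every $X$, for all $m\in C_c((0,\infty))$,
\begin{equation}\label{eq:transplant}
\|m(|D|)\|_{L^p(\R^n)\to L^q(\R^n)}\le\|m(\sqrt P)\|_{L^p(X)\to L^q(X)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:dyadic}]
The upper bound in \eqref{eq:dyadic} follows from \eqref{eq:three} and $\|\tilde\varphi_\lambda\|_{L^p\to L^q}\lesssim\lambda^{n/p-n/q}$. In $\R^n$ the matching lower bound holds by stationary phase, on testing against a bump function at scale $\lambda^{-1}$. So \eqref{eq:transplant} gives the lower bounds in \eqref{eq:dyadic} and \eqref{eq:mult}.

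For the upper bound in \eqref{eq:mult}, suppose that the convolution kernel $\check m$ of $m(|D|)$ is integrable. Let $\mathcal B(|\xi|)$ be the Fourier transform of the normalized measure on the unit sphere, and let $\tilde\varphi=1$ on $[\frac12,2]$. Then
\[
m(\sigma)=\int_{\R^n}\check m(x)\,\tilde\varphi(\sigma)\mathcal B(|x|\sigma)\,dx .
\]
We can write $\tilde\varphi(\sigma)\mathcal B(R\sigma)=\la R\ra^{-\nd}\sum_\pm e^{\pm iR\sigma}\varphi^{R,\pm}(\sigma)$, with $\varphi^{R,\pm}$ bounded in $C_c^\infty((0,\infty))$. By \eqref{eq:three} and Lemma~\ref{lem:basic}(ii), this function of $\sqrt P/\lambda$ is bounded on $L^1$ uniformly in $R$ and $\lambda$. It remains to integrate in $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}, first part]
The frequencies below $\la t\ra^{-1}$ contribute $O(1)$ to \eqref{eq:growth}, by Lemma~\ref{lem:basic}(ii). We sum \eqref{eq:three} over the other dyadic frequencies, with $s$ large. This gives \eqref{eq:growth} with $\gamma=n\vartheta_p$ on every $X$, and with $\gamma=(n-1)\vartheta_p$ if $X$ is not strongly trapping. By \eqref{eq:transplant}, $\gamma_p(X)\ge(n-1)\vartheta_p$ on every $X$. The lower bound under strong trapping is proved in Section~\ref{sec:trap}.
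\end{proof}

\subsection{The critical regularity}\label{subsec:hardy}

We use two facts about $H^1_P$ from \cite[Chapters 4 and 9]{HLMMY} and \cite[\S8]{AMR}.

First, an $L^2$ bounded operator maps $H^1_P$ to $L^1$ if it is uniformly bounded on atoms. Every atom has the form $f=Pf'$, where $f$ and $f'$ are supported in a ball of some radius $a$, with $\|f\|\lesssim a^{-n/2}$ and $\|f'\|\lesssim a^{2-n/2}$.

Second, under Gaussian heat kernel bounds, the complex interpolation spaces between $H^1_P$ and $L^2$ are the spaces $L^p$, $1<p<2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t>0$, and first let $m$ be a symbol of order $-\nd$. The frequencies below $1/t$ give an operator bounded on $L^1$, by Lemma~\ref{lem:basic}(ii). By the same lemma, it suffices to show that for each atom $f$,
\[
\sum_{\lambda\ge1/t\ \rm dyadic}(\lambda t)^{-\nd}\|U(t)\varphi_\lambda f\|_{L^1}\lesssim1 .
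\]
If $a>t$, this follows from \eqref{eq:trivial}. Let $a\le t$. For $\lambda a\ge1$, the summand is $O((\lambda a)^{-1/4})$ by Proposition~\ref{prop:key}. For $\lambda a<1$, we use $f=Pf'$, $\|f'\|_{L^1}\lesssim a^2$ and \eqref{eq:three}, and the summand is $O((\lambda a)^2)$. This proves the $H^1_P\to L^1$ bound, with a constant controlled by finitely many seminorms of $m$.

For $1<p<2$, apply analytic interpolation to the symbols $m(\sigma)\la\sigma\ra^{(n-1)\vartheta_p-\zeta}$ in the strip $0\le\re\zeta\le\nd$. On the left edge the operators are bounded on $L^2$. On the right edge they map $H^1_P$ to $L^1$, with polynomial growth in $\zeta$. The case $p>2$ follows by duality.

Finally, if \eqref{eq:main} held for $m(\sigma)=\la\sigma\ra^{-s}$, then $\|U(t)\varphi_\lambda\|_{L^p\to L^p}\lesssim\la\lambda t\ra^s$. By \eqref{eq:dyadic} and duality, $s\ge(n-1)\vartheta_p$.
\end{proof}

\section{The effect of strong trapping}\label{sec:trap}

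In this section $X$ is strongly trapping, and we prove that $\gamma_p(X)\ge n\vartheta_p$. By duality we may take $1\le p<2$.

Fix $0<\eps<1$, and use \eqref{eq:ext} with $\nu=(1+\eps)/2$. Choose $R\ge\max(R_0,R_\nu)$ so that the quasimodes of Definition~\ref{def:trap} are supported in $\{r\le R\}$. By \eqref{eq:q} we may also assume that
\begin{equation}\label{eq:sign}
(2-\eps)q+rq_1\le Cr^{-2}\|\psi\|_Y^2\qquad\text{for }r\ge R .
\end{equation}
Put $K=\{r\le5R\}$ and take $\varphi=1$ near $1$. We write $\nabla^\perp$ for the component of the gradient orthogonal to $\partial_r$.

\subsection{A radiation bound}

\begin{lemma}\label{lem:rad}
Let $f$ be supported in $K$ with $\|f\|=1$, let $\sigma$ be large, and put $u_1=U(t)\varphi_\sigma f$. Then for $t\ge0$,
\[
\int_{r\ge3R}r^{2-\eps}\big(|\partial_+u_1|^2+|\nabla^\perp u_1|^2\big)\,dg\lesssim\sigma^2 .
\]
\end{lemma}

\begin{proof}
Let $\zeta(r)$ be smooth and non-decreasing, with $\zeta=0$ for $r\le2R$ and $\zeta=r^{2-\eps}$ for $r\ge3R$. Put $\psi=ku_1$. By \eqref{eq:null} and \eqref{eq:sign},
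\begin{align*}
\frac d{dt}\int\zeta\big(\|\partial_+\psi\|_Y^2+q\big)dr&=\int\big(-\zeta'\|\partial_+\psi\|_Y^2+\zeta'q+\zeta q_1\big)dr\\
&\le C\|W_\nu u_1\|^2+C\|\nabla u_1\|^2_{L^2(2R\le r\le3R)} .
\end{align*}
By \eqref{eq:ext} and \eqref{eq:cacc}, the right side has time integral $O(\sigma^2)$. The initial value is $O(\sigma^2)$ by Lemma~\ref{lem:basic}(iii) with $w=r$. The claim follows from \eqref{eq:q}, since the zeroth order terms are bounded by $\int r^{-\eps}|u_1|^2\lesssim1$.
\end{proof}

\subsection{A long-lived state}

For $\sigma>0$ define the lifetime
\[
T(\sigma)=\inf\big\{T\ge1:\ \|\one_{[\sigma-1/T,\,\sigma+1/T]}(\sqrt P)\one_K\|\le\tfrac12\big\}.
\]
It is locally bounded, by the limiting absorption principle.

\begin{lemma}\label{lem:state}
Let $\beta\in C_c^\infty((-4,4))$, with $0\le\beta\le1$ and $\beta=1$ on $[-2,2]$. For every $N$ there are arbitrarily large $\sigma$, a number $T\ge\sigma^N$, a function $f$ supported in $K$ with $\|f\|=1$, and a time $t\sim T^{1+\eps}$, such that
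\[
u(t)=U(t)\beta(T(\sqrt P-\sigma))f\quad\text{satisfies}\quad\|u(t)\|_{L^2(r\ge2T)}\ge\tfrac14 .
\]
\end{lemma}

\begin{proof}
If $\|(P-\sigma_j^2)v_j\|\le\delta\sigma_j$, then the part of $v_j$ with $|\sqrt P-\sigma_j|>2\delta$ has norm at most $\frac12$. So $T(\sigma_j)\ge(2\delta)^{-1}$, and $T(\sigma_j)\ge(2\sigma_j)^N$ for large $j$.

Start from $\sigma=\sigma_j$. If some $\sigma'$ has $|\sigma'-\sigma|\le4/T(\sigma)$ and $T(\sigma')>2T(\sigma)$, replace $\sigma$ by $\sigma'$ and repeat. The total displacement is at most $8/T(\sigma_j)\le1$, so the process stops by local boundedness. We arrive at $\sigma$ and $T=T(\sigma)\ge\sigma^N$ with
\begin{equation}\label{eq:pick}
T(\sigma')\le2T\qquad\text{for }|\sigma'-\sigma|\le4/T .
\end{equation}
Since $T/2<T(\sigma)$, there is a unit vector $f$ supported in $K$ with $\|u(t)\|=\|u(0)\|\ge\frac12$.

We now bound the time that $u$ spends in the compact part. Its time Fourier transform $\hat u(\sigma')$ vanishes unless $|\sigma'-\sigma|\le4/T$. Let $\chi=1$ on $\{r\le4R\}$, with support in $K$. Put
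\[
v=\chi\hat u(\sigma'),\qquad G=(P-\sigma'^2)v=[P,\chi]\hat u(\sigma').
\]
By \eqref{eq:pick},
\[
\|v\|\le2\big\|\one_{|\sqrt P-\sigma'|>1/(3T)}(P-\sigma'^2)^{-1}G\big\| .
\]
The function $G$ is supported in $\{4R\le r\le5R\}$. So \eqref{eq:ext} gives $\|\one_{|\sqrt P-\sigma'|\le\delta}G\|^2\lesssim\delta\|G\|^2$ for $\delta\le1$. Summing over dyadic $\delta$ and using \eqref{eq:cacc}, we get
\[
\|v\|^2\lesssim T\sigma^{-2}\|G\|^2\lesssim T\|\hat u(\sigma')\|^2_{L^2(3R\le r\le6R)} .
\]
Plancherel's theorem and \eqref{eq:ext} now give $\int\|u\|^2_{L^2(r\le4R)}dt\lesssim T$. Using \eqref{eq:ext} once more,
\[
\int_\R\|u(t)\|^2_{L^2(r\le2T)}\,dt\lesssim T^{1+\eps}.
\]
So for $C$ large there is $t\in[CT^{1+\eps},2CT^{1+\eps}]$ with $\|u(t)\|_{L^2(r\le2T)}\le\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}, completed]
Assume \eqref{eq:growth}, and take $\sigma,T,f,t$ from Lemma~\ref{lem:state}. With $u_1$ as in Lemma~\ref{lem:rad},
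\begin{equation}\label{eq:avg}
u(t)=\frac1{2\pi T}\int\hat\beta(t'/T)e^{-i\sigma t'}u_1(t-t')\,dt' .
\end{equation}
Since $\|f\|_{L^p}\lesssim1$, it follows from \eqref{eq:growth} that
\begin{equation}\label{eq:up}
\|u(t)\|_{L^p}\lesssim\sigma^sT^{(1+\eps)\gamma}.
\end{equation}

The part $|t'|\ge t$ of the kernel in \eqref{eq:avg} has mass $O(T^{-\infty})$. So Lemma~\ref{lem:rad} bounds $\partial_+u$ and $\nabla^\perp u$ in $L^2(r\ge T)$ by $O(\sigma T^{-1+\eps/2})$. Also $\|(\partial_t+i\sigma)u\|\le4/T$. Let $0\le\chi\le1$ be smooth, vanishing on $(-\infty,1]$ and equal to $1$ on $[2,\infty)$, and put
\[
\Phi=\chi(r/T)e^{-i\sigma r}u(t).
\]
Then $\|\Phi\|\ge\frac14$ and $\|\nabla\Phi\|\lesssim\sigma T^{-1+\eps/2}$. The heat kernel bound gives Nash's inequality in the form
\[
\|\Phi\|\le\|e^{-\Lambda^2P}\Phi\|+\Lambda\|\nabla\Phi\|\le C\Lambda^{-n\vartheta_p}\|\Phi\|_{L^p}+\Lambda\|\nabla\Phi\|,\qquad\Lambda>0 .
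\]
Taking $\Lambda=cT^{1-\eps/2}/\sigma$ with $c$ small, we obtain
\[
\|u(t)\|_{L^p}\ge\|\Phi\|_{L^p}\gtrsim(T^{1-\eps/2}/\sigma)^{n\vartheta_p}.
\]
Compare this with \eqref{eq:up}. Since $\sigma\le T^{1/N}$ and $T$ is arbitrarily large,
\[
(1-\eps/2)\,n\vartheta_p\le(1+\eps)\gamma+(|s|+n)/N .
\]
Letting $N\to\infty$ and then $\eps\to0$ gives $\gamma\ge n\vartheta_p$.
\end{proof}

\appendix

\section{Local energy decay at low frequencies}\label{app:low}

Low frequency estimates of the following type appear in \cite{VW,RT,BR,BM}. We give a direct proof that covers $n=2$ and any number of ends.

\begin{proposition}\label{prop:low}
Let $\frac12<\nu\le1$. On every asymptotically conic manifold, for all sufficiently small $\lambda$,
\[
\int_\R\|\la\lambda r\ra^{-\nu}U(t)\varphi_\lambda F\|^2dt\lesssim\lambda^{-1}\|F\|^2 .
\]
\end{proposition}

\begin{proof}
Let $\eps>0$ be small, and take $\lambda$ so small that $\eps^2/\lambda\ge R_0$ and $(\lambda/\eps^2)^{1+\mu}\le\eps\lambda$. Until the last step, constants are independent of $\eps$. Put
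\[
u=U(t)\varphi_\lambda F,\qquad w=\la\eps\lambda r\ra^{-\nu},\qquad \Theta=\frac{\one_{\eps^2\le\lambda r\le\eps}}{r|\log\eps|}.
\]
Choose a non-decreasing $\theta(r)$, equal to $0$ for $\lambda r\le\eps^2$ and to $1$ for $\lambda r\ge\eps$, with $|\theta'|+r|\theta''|\lesssim\Theta$. Define
\[
Z=\theta(r)\Big(\int_0^rw^2\Big)\partial_r,\qquad \mathcal I(t)=-\re\la\partial_tu,\ Zu+\tfrac12(\dv Z)u\ra .
\]
The Morawetz identity is
\[
\mathcal I'=\re\int(\nabla Z)(\nabla u,\nabla\bar u)+\tfrac12\bar u\,\nabla u\cdot\nabla\dv Z\ dg .
\]
We have $\int_0^rw^2\ge rw^2$, and $\operatorname{Hess}r\ge(2r)^{-1}(g-dr^2)$ for $R_0$ large. Hence $\nabla Z\ge\frac12\theta w^2g$. A direct computation from \eqref{eq:metric}, using $\int_0^rw^2\lesssim\min(r,(\eps\lambda)^{-1})$ and $\nu\le1$, gives
\[
|\nabla\dv Z|\lesssim\eps\lambda w^2+\Theta .
\]

By Lemma~\ref{lem:basic}(iii), $|u|\lesssim\lambda^{n/2}\|wu\|$ on $\{\lambda r\le1\}$. Since $\|\Theta\|^2\lesssim\lambda^{2-n}/|\log\eps|$, it follows that
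\[
\|\Theta u\|+\lambda\|u\|_{L^2(\lambda r\le\eps)}\lesssim|\log\eps|^{-1/2}\lambda\|wu\| .
\]
So the second term in $\mathcal I'$ is $O(|\log\eps|^{-1/2}\lambda^2\|wu\|^2)$. The same bound holds for
\[
\int(1-\theta)w^2|\nabla u|^2=\re\int(1-\theta)w^2\,\bar u\,Pu-\bar u\,\nabla u\cdot\nabla\big((1-\theta)w^2\big).
\]
Since $\|w\nabla u\|\gtrsim\lambda\|wu\|$, we can fix $\eps$ so that $\mathcal I'\gtrsim\lambda^2\|wu\|^2$. For this $\eps$ we have $|\mathcal I|\lesssim\lambda\|F\|^2$, and integration in $t$ completes the proof.
\end{proof}

\section{Index of notations}

\begin{itemize}
\item $U(t)$, $\varphi_\lambda$, $\vartheta_p$: Section 1.1. The growth exponent $\gamma_p(X)$: \eqref{eq:growth}.
\item $W_\nu$, $N_0$, $D_\lambda$, $\ell$, $\me$: Section 2.2.
\item $\psi$, $k$, $L(r)$, $\partial_\pm$, $q$, $q_1$, $\alpha$: Section 3.1.
\item Uniform Fourier integral operators: \eqref{eq:FIO}. The angular momentum $J$: Section 4.2.
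\item Microlocal cutoffs, their rays, and charts of type $(b,\tau)$: Section 4.3.
\item The lifetime $T(\sigma)$: Section 6.2.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AMR} P. Auscher, A. McIntosh, E. Russ, Hardy spaces of differential forms on Riemannian manifolds, \emph{J. Geom. Anal.} 18 (2008).
\bibitem{Be} R. M. Beals, $L^p$ boundedness of Fourier integral operators, \emph{Mem. Amer. Math. Soc.} 38 (1982).
\bibitem{Bo} J.-M. Bouclet, Normal form of the metric for a class of Riemannian manifolds with ends, \emph{Osaka J. Math.} 51 (2014).
\bibitem{BM} J.-M. Bouclet, H. Mizutani, Global in time Strichartz inequalities on asymptotically flat manifolds with temperate trapping, arXiv:1602.06287.
\bibitem{BR} J.-M. Bouclet, J. Royer, Sharp low frequency resolvent estimates on asymptotically conical manifolds, \emph{Comm. Math. Phys.} 335 (2015).
\bibitem{BZ} N. Burq, M. Zworski, Geometric control in the presence of a black box, \emph{J. Amer. Math. Soc.} 17 (2004).
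\bibitem{CV} F. Cardoso, G. Vodev, Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II, \emph{Ann. Henri Poincar\'e} 3 (2002).
\bibitem{CR} S. Coriasco, M. Ruzhansky, Global $L^p$ continuity of Fourier integral operators, \emph{Trans. Amer. Math. Soc.} 366 (2014).
\bibitem{DR} M. Dafermos, I. Rodnianski, A new physical-space approach to decay for the wave equation with applications to black hole spacetimes, in \emph{XVIth International Congress on Mathematical Physics}, 2010.
\bibitem{Fr} F. G. Friedlander, Radiation fields and hyperbolic scattering theory, \emph{Math. Proc. Cambridge Philos. Soc.} 88 (1980).
\bibitem{GS} G. Garrig\'os, A. Seeger, Characterizations of Hankel multipliers, \emph{Math. Ann.} 342 (2008).
\bibitem{GSC} A. Grigor'yan, L. Saloff-Coste, Surgery of the Faber--Krahn inequality and applications to heat kernel bounds, \emph{Nonlinear Anal.} 131 (2016).
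\bibitem{GHS} C. Guillarmou, A. Hassell, A. Sikora, Restriction and spectral multiplier theorems on asymptotically conic manifolds, \emph{Anal. PDE} 6 (2013).
\bibitem{HZ} A. Hassell, J. Zhang, Global-in-time Strichartz estimates on nontrapping, asymptotically conic manifolds, \emph{Anal. PDE} 9 (2016).
\bibitem{HLMMY} S. Hofmann, G. Lu, D. Mitrea, M. Mitrea, L. Yan, Hardy spaces associated to non-negative self-adjoint operators satisfying Davies--Gaffney estimates, \emph{Mem. Amer. Math. Soc.} 214 (2011).
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.
\bibitem{IS} K. Ito, E. Skibsted, Stationary scattering theory on manifolds, I, arXiv:1602.07488.
\bibitem{JZ} Q. Jia, J. Zhang, The effect of geometric focusing on dispersive estimates for the Schr\"odinger and wave equations, arXiv:2606.09280.
\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).
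\bibitem{LL} H.-Q. Li, N. Lohou\'e, Estimations $L^p$ des solutions de l'\'equation des ondes sur certaines vari\'et\'es coniques, \emph{Trans. Amer. Math. Soc.} 355 (2003).
\bibitem{MT} J. Metcalfe, D. Tataru, Global parametrices and dispersive estimates for variable coefficient wave equations, \emph{Math. Ann.} 353 (2012).
\bibitem{Mi} A. Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, \emph{J. Fac. Sci. Univ. Tokyo} 27 (1980).
\bibitem{Mo} C. S. Morawetz, The limiting amplitude principle, \emph{Comm. Pure Appl. Math.} 15 (1962).
\bibitem{MS} D. M\"uller, A. Seeger, Regularity properties of wave propagation on conic manifolds and applications to spectral multipliers, \emph{Adv. Math.} 161 (2001).
\bibitem{NZ} S. Nonnenmacher, M. Zworski, Quantum decay rates in chaotic scattering, \emph{Acta Math.} 203 (2009).
\bibitem{OS} J. Oliver, J. Sterbenz, A vector field method for radiating black hole spacetimes, \emph{Anal. PDE} 13 (2020).
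\bibitem{Pe} J. C. Peral, $L^p$ estimates for the wave equation, \emph{J. Funct. Anal.} 36 (1980).
\bibitem{Ra} J. V. Ralston, On the construction of quasimodes associated with stable periodic orbits, \emph{Comm. Math. Phys.} 51 (1976).
\bibitem{RT} I. Rodnianski, T. Tao, Effective limiting absorption principles, and applications, \emph{Comm. Math. Phys.} 333 (2015).
\bibitem{SSS} A. Seeger, C. D. Sogge, E. M. Stein, Regularity properties of Fourier integral operators, \emph{Ann. of Math.} 134 (1991).
\bibitem{VW} A. Vasy, J. Wunsch, Morawetz estimates for the wave equation at low frequency, \emph{Math. Ann.} 355 (2013).
\bibitem{WXZZ} J. Wang, C. Xu, F. Zhang, J. Zhang, $L^p$-estimates for the wave equation with partial inverse-square potentials, arXiv:2603.27111.
\bibitem{Ya} K. Yajima, The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators, \emph{J. Math. Soc. Japan} 47 (1995).
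\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
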